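# The Blaschke–Bol problem: all hexagonal 3-webs of circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smooth hexagonal 3-webs of circular arcs in the plane, solving a problem posed by Blaschke and Bol in 1938. No algebraicity, degree or symmetry assumption is made. Every such web arises from one of six explicit constructions. In particular, its polar curve is algebraic of degree at most six.

## 1. Introduction

A 3-web consists of three pairwise transversal foliations of a plane domain. It is *hexagonal* if locally the foliations have first integrals $u_1,u_2,u_3$, with nonzero differentials, such that
$$u_1+u_2+u_3=0.$$
Blaschke and Bol [3, p. 31] asked for all hexagonal webs whose leaves are circular arcs. Throughout, lines count as circles, and we identify the plane, with complex coordinate $z$, with a punctured sphere.

A circle on the sphere is represented by the pole of its plane. A web of circles therefore gives three *polar arcs* in $\mathbb{RP}^3$. Their Zariski closure, when it is a curve, is the *polar curve*.

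**Previous results.** The following classes had been treated.

- Graf and Sauer [5] showed that hexagonal webs of lines consist of the tangents to a curve of class three. Volk [14] and Strubecker [13] treated coplanar polar arcs.
- Shelekhov [11] classified webs of three pencils, completing work of Blaschke, Wunderlich, Balabanova, Erdoğan and Lazareva. He also treated a Cartesian net with an arbitrary third family [12]; see also [6].
- Agafonov classified webs with a reducible polar cubic and webs with a one-parameter Möbius symmetry [1]. He treated polar twisted cubics in [2].

Further examples are due to Wunderlich [15] and Nilov [7]. The analogous problem on Darboux cyclides was solved in [9]. The planar problem remained open, and it was not known whether the polar arcs must be algebraic.

**Theorem.** *Every $C^\infty$ hexagonal 3-web of circles is real analytic. Near each point of a dense open subset of its domain, it is Möbius equivalent to a piece of one of the webs I–VI below. Conversely, each of these is a hexagonal web of circles wherever its three foliations are transversal.*

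**I. Projected linear webs.** The central projection of a Graf–Sauer web from a plane to the sphere.

**II. Symmetric webs.** The orbits of a one-parameter group of rotations, homotheties or translations, together with the images of two circles under that group.

**III. Triangle webs.** Fix $\rho_1,\rho_2,\rho_3>0$ and put
$$z=\frac{\zeta_1-\zeta_3}{\zeta_2-\zeta_3},\qquad |\zeta_j|=\rho_j .$$
The leaves are the level curves of the three functions $\arg(\zeta_j/\zeta_k)$.

**IV. Product and sum webs.** Let $\alpha,\beta$ run over two fixed circles $C_1,C_2$, and put $z=\alpha\beta$ or $z=\alpha+\beta$. Two foliations are $\alpha=\text{const}$ and $\beta=\text{const}$. For the product, the third is either $|z|=\text{const}$ or $\arg z=\text{const}$. For the sum, it is $\operatorname{Re}z=\text{const}$.

**V. Parabola webs.** With real constants $b_j,c_j$ and real variables $s,t$, put
$$z=\frac{s+it}{(b_0+ib_1s)(c_0+ic_1t)} .$$
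The leaves are the level curves of $s$, $t$ and $|z|$.

**VI. Square-root webs.** Realize the sphere as a quadric $Q(x_0,\dots,x_3)=0$ in $\mathbb{RP}^3$, with $Q$ of signature $(3,1)$, in one of three ways.

- **(a)** $Q\in\operatorname{span}(x_0^2,\ x_1^2-2x_0x_2,\ x_2^2-2x_1x_3,\ x_3^2)$. The first integrals are the three roots of $x_0+x_1t+x_2t^2+x_3t^3$.
- **(b)** $Q\in\operatorname{span}(x_0^2,\ x_1^2-2x_0x_2,\ x_2^2,\ x_3^2)$. The first integrals are $x_3/x_2$ and the two roots of $x_0+x_1t+x_2t^2$.
- **(c)** $Q$ is diagonal. The first integrals are $x_1/x_0,\ x_2/x_0,\ x_3/x_0$, or else $x_1/x_0,\ x_2/x_1,\ x_3/x_2$.

The types overlap for special parameter values. Inspecting them gives the following.

**Corollary.** *The polar arcs of a hexagonal web of circles are algebraic. The polar curve is an irreducible cubic, or it has at most three components, each a line or a conic.*

The main new statement is that the list is complete. Types II and III go back to Wunderlich, and V is a web of Nilov together with its degenerations. The general webs of type IV appear to be new. Type VI(a) includes real webs missing from the classification in [2]. Section 7 gives examples of both.

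The proof rests on a dichotomy for each pair of foliations. Either the angle between their leaves is a sum of two functions of one variable, or a Galois conjugation exchanges the two intersection points of the leaves. The first alternative produces a doubly ruled surface. The second produces further circles, which form Miquel configurations.

## 2. Preliminaries

Let $Q(x)=\langle x,x\rangle$ have signature $(3,1)$. A point of the sphere is a null line $p$. A circle is a unit vector $a$, which we identify with the linear form $\langle a,\cdot\rangle$. The cosine of the angle between circles $a,b$ is $\pm\langle a,b\rangle$. The complexified sphere is $\mathbb P^1\times\mathbb P^1$, with coordinates $z,\bar z$, and circles are smooth conics on it.

A *pencil* is a line in the projective space of circles. Every pencil is Möbius equivalent to the level curves of $|z|$, $\arg z$ or $\operatorname{Re}z$.

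We denote the leaves by $a_i(u_i)$ and write $(u,v,w)=(u_1,u_2,u_3)$. After Lemma 2 we shrink the domain and move the base point freely.

Besides elementary algebraic geometry, we use three known results.

- **(GS)** Suppose three holomorphic arcs in $\mathbb{CP}^2$ meet a line transversally at distinct points. If they have local parameters whose sum vanishes at their intersections with every nearby line, then they lie on a cubic. This is the Graf–Sauer theorem in holomorphic form, a case of the converse of Abel's theorem [3, 8].
- **(R)** An invertible regular function on a product of two irreducible complex varieties is a product of invertible functions on the factors (Rosenlicht [10]).
- **(D)** A doubly ruled analytic surface in $\mathbb{CP}^3$ lies in a plane or a smooth quadric.

A *bilinear fraction* is a function $\ell_1(s,t)/\ell_2(s,t)$ that depends on both variables, where the $\ell_j$ are complex forms of bidegree $(1,1)$ on $\mathbb P^1\times\mathbb P^1$. Such a form is either reducible or defines the graph of a Möbius map.

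**Lemma 1.** *If $\ell_2$ is reducible, a bilinear fraction equals $\alpha(s)\beta(t)+\mathrm{const}$ or $\alpha(s)+\beta(t)$, with Möbius functions $\alpha,\beta$. Every bilinear fraction has this form after composition with a Möbius map.*

*Proof.* If $\ell_2$ is reducible, the fraction is $A\alpha\beta+B\alpha+C\beta+D$ for some Möbius functions $\alpha(s),\beta(t)$. This is a sum if $A=0$, and a product plus a constant otherwise. The span of $\ell_1,\ell_2$ always contains a reducible form, because reducibility is one quadratic condition. ∎

**The listed webs are hexagonal.** Their leaves are plane sections of the sphere or Möbius images of circles. Hexagonality is classical for I and II. For III use the three arguments, and for IV use the additivity of $\log|z|$, $\arg z$ or $\operatorname{Re}z$.

In V and VI, the squares of the three first integrals satisfy an equation of degree one in each square. For V it is
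$$|z|^2(b_0^2+b_1^2s^2)(c_0^2+c_1^2t^2)=s^2+t^2.$$
For VI it is $Q=0$. In (a) and (b), note that if $P$ is the polynomial in question, the coefficients of $P(t)P(-t)$ are among the listed quadratic forms up to sign. Thus one square is a bilinear fraction in the other two. Lemma 1 gives an additive relation, after taking logarithms if necessary and then real or imaginary parts.

**Lemma 2.** *A smooth hexagonal web of circles is analytic.*

*Proof.* Let all $u_i$ vanish at the given point. Differentiating $\langle a_3(u_3),p\rangle=0$ shows that $\langle a_3',p\rangle\ne0$. Replace $a_3$ by its Taylor polynomial of degree five and solve this equation for the parameter. This gives an analytic function $y=u_3+O(u_3^6)$. Complete it to analytic coordinates $(x,y)$.

A circle transversal to $y=0$ is locally a graph $x=\sum C_ky^k$. It is determined by its 2-jet, and $C_3,C_4,C_5$ are analytic functions of $C_0,C_1,C_2$.

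Write the leaves $u_1=\tau$ and $u_2=-\tau$ as $x=A(\tau,y)$ and $x=B(\tau,y)$. Then $A(\tau,w)=B(\tau+w,w)+O(w^6)$, so their coefficients satisfy
$$A_k=\sum_{j=0}^k\frac{B_j^{(k-j)}}{(k-j)!},\qquad 0\le k\le5 .$$
For $j\le2$, give $B_j^{(n)}$ weight $j+n$. The equations with $k\le2$ express $A_0,A_1,A_2$, and hence $A_3,A_4,A_5$, through quantities of weight at most two. For $j\ge3$, the term $B_j^{(k-j)}$ involves only weights less than $k$. Differentiating the $k$-th equation $5-k$ times therefore gives, for $k=3,4,5$,
$$\sum_{j=0}^2\frac{B_j^{(5-j)}}{(k-j)!}=\text{an analytic function of quantities of weight}\le4 .$$
The rows of this system are proportional to $(1,k,k(k-1))$, so they are independent. Hence $B_0,B_1,B_2$ solve an analytic system of ordinary differential equations in normal form, and $a_2$ is analytic. By symmetry so are $a_1$ and $a_3$. The implicit function theorem finishes the proof. ∎

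**Lemma 3.** *Let $q_i(u_i)$ be nonconstant holomorphic arcs in a projective space. Suppose the three points are distinct and collinear for generic parameters with $u_1+u_2+u_3=0$. Then the arcs are coplanar. If they do not all lie on one line, their Zariski closure is a cubic, and a component of degree $m$ contains exactly $m$ of the arcs.*

*Proof.* Lift to vectors and write $q_3=\lambda q_1+\mu q_2$ with $\lambda\mu\neq0$. Applying $\partial_u-\partial_v$ gives
$$\lambda q_1'-\mu q_2'\in\operatorname{span}(q_1,q_2).$$
So every tangent of the first arc meets every tangent of the second. If both arcs are straight, they are coplanar.

Otherwise, say the second arc is not straight. Its projection from a generic tangent of the first has zero derivative. It therefore lies in a plane containing that tangent. This plane is unique, so it contains the first arc. In both cases the plane also contains the third arc.

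If the line $q_1q_2$ depended on at most one parameter, it would contain one of these two arcs. It would then be fixed and contain all three. Otherwise it fills an open set of lines, and (GS) applies. Intersecting the cubic with a generic such line gives the last assertion. ∎

If the polar arcs are coplanar, the planes of all leaves pass through one point. Projection from that point straightens the web, which is then of type I.

**From now on the polar arcs are not coplanar.** By Lemma 3 we may assume that $a_1,a_2,a_3$ are linearly independent. Also, no point lies on all circles of the web.

## 3. Pairs of foliations

Let $\theta_i$ be the direction angle of the $i$-th leaf. Call the pair $\{i,j\}$ *additive* if
$$\theta_i-\theta_j=\varphi(u_i)+\psi(u_j).$$
This property is Möbius invariant. Each pair has exactly one of three types:

- **P:** all circles of both families pass through one point;
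- **B:** the pair is additive but not of type P;
- **N:** the pair is not additive.

A pair of type P is additive, as one sees by sending the common point to infinity.

Write the $i$-th leaf as $\bar z=A_i(z)$, where $A_i\in SL_2(\mathbb C)$ acts as a Möbius map. The entries of $A_i$ are linear coordinates of $a_i$. Along the leaf, $d\bar z/dz=e^{-2i\theta_i}$. With a suitable branch of $\theta_i$, this gives
$$A_i\binom z1=e^{i\theta_i}\binom{\bar z}1 .\tag{1}$$

**Lemma 4.** *Let $\{1,2\}$ be of type B.*

1. *There are real parameters $s(u),t(v)$ in which $z$ is a bilinear fraction. The homogeneous coordinates of $a_2$ are polynomials of degree at most two in $t$.*
2. *If the second family is a pencil, then $\theta_1-\theta_2$ depends only on $v$.*

*Proof.* Put $A=e^{-i\varphi(u)}A_1$ and $B=e^{i\psi(v)}A_2$. By (1), $A$ and $B$ agree on the vector $(z,1)$. Their graphs are lines in $\mathbb P(\mathbb C^2\oplus\mathbb C^2)$, and these lines meet at a point lying over $(z,\bar z)$. For complex $u,v$, the intersection points sweep out a doubly ruled surface.

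Suppose this surface is a plane $\lambda(\xi)+\mu(\eta)=0$. Then all $A(u)$ and $B(v)$ map $\ker\lambda$ to $\ker\mu$, so the complexified circles have a common point. That point is real, since both intersection points of two crossing circles are real. This would be type P.

By (D), the surface is therefore a smooth quadric. Its Segre parametrization makes $z$ a bilinear fraction in parameters $s(u),t(v)$. For fixed real $v$, the point $z$ moves on a circle, and hence so does $s(u)$. A Möbius change makes $s$ real, and likewise $t$.

The Plücker coordinates of the graph of $B$ are, up to order and signs, $e^{-i\psi}$, the four entries of $A_2$, and $e^{i\psi}$. For a ruling of a smooth quadric, they trace a smooth conic parametrized by $t$. This completes part 1.

If $\varphi$ is nonconstant, evaluate $\langle a_1,a_2\rangle=\pm\cos(\varphi+\psi)$ at two values of $u$. This expresses $e^{\pm i\psi}$ linearly in $a_2$. For a pencil, the Plücker coordinates would then lie on a line, a contradiction. ∎

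Let $K_i$ be the field of meromorphic germs in $u_i$, inside the field of meromorphic germs in $(u,v)$. Any two of the $K_i$ are linearly disjoint over $\mathbb C$. Thus, for $i\ne j$ and any field $\mathbb C\subset E\subset K_i$,
$$EK_j\cap K_i=E.\tag{2}$$

**Lemma 5.** *Put $\varepsilon=e^{i(\theta_1-\theta_2)}$. If $\varepsilon\in K_1K_2$, then $\{1,2\}$ is additive. In particular, this holds if $p$ is defined over $K_1K_2$.*

*Proof.* Choose finitely generated $\mathbb C$-algebras $R_j\subset K_j$ that contain the coordinates of $a_j$ and satisfy $\varepsilon\in\operatorname{Frac}(R_1\otimes R_2)$. After localizing we may assume they are smooth. Then $R_1\otimes R_2$ is an integrally closed domain. Since
$$\varepsilon+\varepsilon^{-1}=\pm2\langle a_1,a_2\rangle,\tag{3}$$
both $\varepsilon$ and $\varepsilon^{-1}$ are integral over it. So $\varepsilon$ is a unit, and (R) gives $\varepsilon=f(u)g(v)$. The last assertion follows from (1). ∎

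We will also use the following observation.

**(S)** *If the third family is a pencil, and $\theta_1-\theta_3$ and $\theta_2-\theta_3$ depend only on $w$, then the web is of type II.* Indeed, the one-parameter Möbius group whose orbits form the pencil preserves $w$ and angles. Hence it preserves the other two foliations.

Up to order, the three pairs have types BB∗, NN∗, PPN, PBN, PPP or PPB, where ∗ is arbitrary. Section 4 treats BB∗, Section 6 treats NN∗, and Section 5 treats the rest.

## 4. Two pairs of type B

**Proposition 6.** *If $\{1,3\}$ and $\{2,3\}$ are of type B, the web is of type II or III.*

*Proof.* If the third family is a pencil, apply Lemma 4(2) and (S). Assume it is not. Its polar arc then lies on a smooth conic, which each of the two parameters supplied by Lemma 4 parametrizes bijectively. We may take these parameters to be the same, say $r(w)$. Thus
$$z=M_r(s)=N_r(t),$$
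where the matrices $M_r,N_r$ have entries linear in $r$.

The family $\Phi_r=N_r^{-1}M_r$ is nonconstant by transversality, and it sends $s$ to $t$. By hexagonality, $\Phi_{r(0)}^{-1}\Phi_{r(w)}$ sends $s(u)$ to $s(u+w)$. It is therefore a local one-parameter group $\exp(wX)$, and lies in the span of $I$ and $X$. Hence $r\mapsto\Phi_r$ maps onto a line in the projective space of matrices. This map has degree one or two.

*Degree two is impossible.* There would be an involution $\iota$ with $\Phi_{\iota r}=\Phi_r$, so that for generic $r$
$$M_{\iota r}M_r^{-1}=N_{\iota r}N_r^{-1}\ne1\quad\text{in }PGL_2(\mathbb C).$$
Fix a generic real $r_0$. By Lemma 1, the maps $g_r=M_rM_{r_0}^{-1}$ lie in a group $G$ conjugate to $\{z\mapsto\lambda z\}$ or to $\{z\mapsto z+\lambda\}$. The maps $\tilde g_r=N_rN_{r_0}^{-1}$ also lie in such a group. A group of this kind is determined by the fixed points of any nonidentity element, so the two groups coincide.

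For real $r$, the maps $\tilde g_r^{-1}g_r=N_{r_0}\Phi_rM_{r_0}^{-1}$ preserve the circle $C=\{r=r_0\}$. They form a nonconstant family, so a one-parameter subgroup of $G$ preserves $C$. As $G$ is commutative, this subgroup preserves every leaf $g_rC$. These leaves then form a pencil, contrary to assumption.

*Degree one.* Now $t$ is a real bilinear fraction in $(s,r)$. A generic curve $t=\text{const}$ is irreducible of bidegree $(1,1)$, and on it $z=N_r(t)$ has degree one. Two $(1,1)$ curves have intersection number two. So this curve contains a common zero of the numerator and denominator of $M_r(s)$. There are only finitely many such zeros. Hence one of them, $e$, lies on all curves $t=\text{const}$.

Suppose $e$ is real, and move it to $(\infty,\infty)$. Then $z$ and $t$ are ratios of affine functions of $(s,r)$, and all leaves are straight in the $(s,r)$-plane. The complex span of the numerator and denominator of $z$ contains a nonzero real affine function, by a dimension count. A Möbius change of $z$ makes this function the denominator. Then $(s,r)\mapsto z$ is a real projective map, and all leaves pass through $z=\infty$. This is excluded.

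So $e\ne\bar e$. Both points lie on all curves $t=\text{const}$, so they differ in both coordinates. Choose Möbius coordinates in which the real loci are $|s|=|r|=1$, with $e=(\infty,\infty)$ and $\bar e=(0,0)$. Put $y=(s,r,1)$. The leaves are the level curves of the ratios $y_j/y_k$, and $z$ is a ratio of two linear forms in $y$.

Let $(k_1:k_2:k_3)$ be the common zero of these forms. If all $k_j\ne0$, set $\zeta_j=y_j/k_j$. A Möbius change of $z$ then gives type III. If, say, $k_3=0$, a Möbius change gives $z=\lambda_1s+\lambda_2r$. This web is invariant under rotations, with orbits $s/r=\text{const}$, so it is of type II. ∎

## 5. The remaining cases with two additive pairs

**Proposition 7.** *Suppose $\{1,3\}$ is of type P, $\{2,3\}$ is additive, and $\{1,2\}$ is of type N. Then the web is of type II or IV.*

*Proof.* Write $\theta_1-\theta_3=\varphi(u)+\chi_1(w)$ and $\theta_3-\theta_2=\psi(v)+\chi_2(w)$. For $D=\partial_u-\partial_v$ we get
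$$D\varepsilon/\varepsilon=i(\varphi'-\psi')\in K_1K_2 .$$
By Lemma 5 and (3), $\varepsilon$ is quadratic over $K_1K_2$, with conjugate $\varepsilon^{-1}$. Derivations extend uniquely to algebraic extensions, so the conjugation commutes with $D$. It thus both fixes and negates $D\varepsilon/\varepsilon$. Consequently $\theta_1-\theta_2$ depends only on $w$, and $\varphi'=\psi'=\kappa$ is a real constant.

Send the common point $e$ of families 1 and 3 to infinity.

Suppose $\kappa=0$. If the third family is a pencil, apply (S). Otherwise it spans $e^\perp$. Since $\langle a_2,a_3\rangle$ depends only on $w$, the vector $a_2'$ is then a nonzero multiple of $e$. Now $\langle a_2,a_2'\rangle=0$ puts $e$ on all circles of the web, which is excluded.

Suppose $\kappa\ne0$. After rescaling the $u_i$ and rotating, the first family consists of the lines
$$\operatorname{Re}(ze^{-iu})=h(u).$$
The second family does not consist of lines. Let its centres be $m(v)$ and its radii $1/k(v)$. Then
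$$\pm\cos(\theta_1-\theta_2)=k\,\bigl(\operatorname{Re}(me^{-iu})-h\bigr).$$
Applying $D$ gives
$$k'h-kh'=\operatorname{Re}\bigl(((km)'+ikm)e^{-iu}\bigr).\tag{4}$$
Fixing $v$ shows that $h'-\mu h\in\operatorname{span}(\cos u,\sin u)$ for some real $\mu$. Moving the origin adds an arbitrary element of this span to $h$. We may therefore assume $h=h_0e^{\mu u}$.

Both sides of (4) must now vanish. Hence $km=m_0e^{-iv}$ and $h_0(k'-\mu k)=0$. The second family consists of the circles $k^{-1}e^{-iv}C$, where $C=\{|\zeta-m_0|=1\}$.

If $h_0\ne0$, the map $z\mapsto e^{(\mu+i)\tau}z$ acts by $(u,v)\mapsto(u+\tau,v-\tau)$. Its orbits would be the third leaves, but these orbits are not straight. So $h_0=0$, and the first foliation is $\arg z=\text{const}$.

Write $z=k^{-1}e^{-iv}\zeta$. Then $\zeta\in C$ and $\operatorname{Re}(\zeta e^{iw})=0$, so $\zeta$ depends only on $w$. Thus $z$ is a function of $v$ times a function of $w$. Each factor traces a circle, because the leaves are circles. This is type IV. ∎

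**Proposition 8.** *If $\{1,3\}$ and $\{2,3\}$ are of type P and $\{1,2\}$ is additive, the web is of type IV.*

*Proof.* The two common points are distinct; send them to $\infty$ and $0$. Then $\arg z=\gamma(w)$, and the first two families have polar equations
$$|z|\cos(\gamma-f(u))=h(u),\qquad |z|=k(v)\cos(\gamma-g(v)).$$
Here $\theta_1-\theta_2=f+g-2\gamma$ modulo $\pi$. Additivity gives $\gamma''=0$, so we may take $\gamma=u+v$.

Put $c_1=\cos(u+v-f)$ and $c_2=\cos(u+v-g)$. Then $c_1c_2=h/k$. Applying $\partial_u\partial_v\log$ gives
$$\frac{1-f'}{c_1^2}+\frac{1-g'}{c_2^2}=0 .$$
If $f'\not\equiv1$, then $c_1/c_2$, like $c_1c_2$, is a function of $u$ times a function of $v$. It follows that $0=\partial_u\partial_v\log c_1=-(1-f')/c_1^2$, a contradiction. So $f=u+v_0$ for a constant $v_0$, and
$$z=h(u)e^{iu}\cdot\frac{e^{iv}}{\cos(v-v_0)} .$$
This is a product web. ∎

## 6. Two pairs of type N

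Assume that $\{1,3\}$ and $\{2,3\}$ are of type N.

### 6.1. Involutions

Let $F_i\subset K_i$ be the field generated over $\mathbb C$ by the ratios of the coordinates of $a_i$ and all their derivatives. Put $F=F_1F_2F_3$. Since the $a_i$ are independent, $p$ is defined over $F$.

Let $\{i,j,k\}=\{1,2,3\}$. The point $p$ is one of the two intersection points of $a_i$ and $a_j$. So $F_iF_j(p)$ has degree at most two over $F_iF_j$, and is therefore closed under differentiation. The circle $a_k$ is rationally determined by $p$ and its first two derivatives along the $k$-th leaf. Hence
$$F=F_iF_j(p),\qquad [F:F_iF_j]\le2 .$$

If $\{i,j\}$ is of type N, Lemma 5 shows that this degree is two and that $F\cap K_iK_j=F_iF_j$. Every index belongs to such a pair, so (2) gives
$$F\cap K_i=F_i\qquad(i=1,2,3).$$

Whenever $[F:F_iF_j]=2$, let $\sigma_k$ be the nontrivial automorphism of this extension. Thus $\sigma_1$ and $\sigma_2$ exist, and $\sigma_3$ may exist. By uniqueness, $\sigma_k$ commutes with differentiation and with complex conjugation. In particular it preserves $F\cap K_k=F_k$, which is the kernel of differentiation along the $k$-th leaf. The $\sigma_k$ therefore commute with each other. Moreover,
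$$a_k^*:=\sigma_ka_k$$
is a circle depending only on $u_k$.

For $g$ in the group generated by the $\sigma_k$, the point $gp$ is the unique common point of the planes $ga_1,ga_2,ga_3$. *These points are distinct.* Indeed, suppose $gp=p$ and $g$ involves $\sigma_k$. Then $p$ lies on $a_i,a_j,a_k^*$, so $\sigma_kp=p$. This contradicts $F=F_iF_j(p)$. The same argument shows $a_k^*\ne a_k$.

### 6.2. Three involutions

**Proposition 9.** *If $\sigma_3$ exists, the web is of type VI.*

*Proof.* The three quadrics $q_i=a_ia_i^*$ meet exactly in the eight distinct points $gp$. They form a reduced complete intersection, so they generate the ideal of these points. Since $Q$ vanishes at the points,
$$Q\in\operatorname{span}(q_1,q_2,q_3).$$
Thus the projective classes $[q_i]$ modulo $Q$ are collinear.

The class $[q_i]$ determines the unordered pair of circles $\{a_i,a_i^*\}$. So the classes are nonconstant. They are distinct, because they depend on different variables. They cannot all stay on one line: otherwise every quadric of that pencil would vanish at the generic point $p$.

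By Lemma 3, the classes trace a plane cubic. In particular, $Q$ and all the $q_i(u_i)$ span a four-dimensional space $W$ of quadratic forms.

*Degree count.* Let $\Gamma_i$ be the component of the cubic containing $[q_i]$, and let $m_i$ be its degree. The Zariski closure $Z_i$ of the arc $(a_i,a_i^*)$ in $\mathbb P^3\times\mathbb P^3$ is invariant under exchange of the factors, as one sees by applying $\sigma_i$. It is therefore an irreducible double cover of $\Gamma_i$, and is determined by $\Gamma_i$.

The hyperplane class of $\Gamma_i$ pulls back to $\mathcal O(1,1)$. By symmetry, $\mathcal O(1,0)$ has degree $m_i$ on $Z_i$. So the first projection $X_i$ of $Z_i$ has degree at most $m_i$.

On the other hand, $X_i$ contains at least $m_i$ of the polar arcs, so the plane $p^\perp$ meets it in at least $m_i$ points. Hence $\deg X_i=m_i$, the curve $X_i$ contains exactly $m_i$ arcs, and $Z_i\to X_i$ is birational. In particular, $\sigma_i$ induces a real involution of $X_i$.

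The polar curve is thus a twisted cubic, a conic and a line, or three lines. Parametrize a component of degree $m$ over $\mathbb C$ by
$$P(t)=x_0+x_1t+\dots+x_mt^m,$$
with independent linear forms $x_j$, so that the involution is $t\mapsto-t$. Then $W$ contains all coefficients of $P(t)P(-t)$. If the involution has a real fixed point, both fixed points are real, and this parametrization can be taken real.

*Twisted cubic.* The four coefficients span $W$, which gives the form in VI(a). It remains to check reality. An involution without real fixed points is $t\mapsto-1/t$ in some real parameter. Identify $\mathbb R^4$ with the real cubic polynomials in that parameter, and put $JP(t)=t^3P(-1/t)$. Then $J^2=-1$, and $W$ is spanned by the coefficients of $P\cdot JP$. Hence $Q\circ J=-Q$, which is impossible in signature $(3,1)$.

*Conic and line.* Write the line as $y_0+y_1t$. Since the arcs are not coplanar, we may assume that $x_3:=y_1$ is independent of the conic's forms $x_0,x_1,x_2$. Then
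$$W=\operatorname{span}(x_0^2,\ x_1^2-2x_0x_2,\ x_2^2,\ x_3^2).$$
The only forms of rank one in $W$ are multiples of $x_0^2$, $x_2^2$ and $x_3^2$. Since $y_0^2\in W$, we may assume $y_0=x_2$, reversing the conic's parameter if necessary. This point is the intersection of the two components, so it is real. Both involutions fix it. We obtain VI(b).

*Three lines.* The six fixed points of the involutions span the space of linear forms, and their squares lie in $W$. Choose a basis among them. Then $W$ consists of the diagonal forms, so each fixed point is proportional to a basis vector.

The lines are therefore three edges of a tetrahedron that cover all four vertices. They form a star or a path. Each line meets another in a vertex, which is a real fixed point. We obtain VI(c). ∎

### 6.3. Two involutions

**Proposition 10.** *If $F=F_1F_2$, the web is of type IV, V or VI(c).*

*Proof.* The four distinct points $p,\sigma_1p,\sigma_2p,\sigma_1\sigma_2p$ lie on $a_3$.

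**Step 1: $z$ is a bilinear fraction in real parameters $s(u),t(v)$.**

By Lemma 5, the pair $\{1,2\}$ is additive. For type B, use Lemma 4.

For type P, send the common point to infinity. Then $a_1,a_1^*,a_2,a_2^*$ are lines in the plane, while $a_3$ is a smooth conic. The three plane conics $a_1a_1^*$, $a_2a_2^*$ and $a_3$ are distinct and pass through our four points. Hence they lie in a pencil.

As in Proposition 9, Lemma 3 shows that they trace a plane cubic in the space of conics. The component containing the smooth conics $a_3$ differs from those containing the line pairs.

The degree count of Proposition 9 applies to the line pairs, with $\mathbb P^2\times\mathbb P^2$ in place of $\mathbb P^3\times\mathbb P^3$. It shows that the first two families are either two pencils of lines, or both the tangents to one smooth conic. In either case the intersection point of $a_1$ and $a_2$ has homogeneous coordinates bilinear in real parameters $s,t$. For the conic they are $(st:-s-t:1)$ in a suitable basis.

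**Step 2: the involutions act on $s$ and $t$ by Möbius maps.**

Since $z\in F_1F_2$, we have $s\in F_1K_2\cap K_1=F_1$. Similarly $t\in F_2$. Put $s^*=\sigma_1s$ and $t^*=\sigma_2t$. These differ from $s$ and $t$, because the involutions move $p$.

Write $z=\ell_1/\ell_2$. The four products $\ell_j\bar\ell_k$ are homogeneous coordinates of a parametrization $p(S,T)$ of the sphere. The polynomial
$$G(S,T)=\langle a_3,p(S,T)\rangle$$
has degree at most two in each variable. We scale it to have coefficients in $F_3$.

The polynomial $G(S,t)$ is nonzero because $a_2\ne a_3$. Its roots are $s$ and $s^*$, so $s^*\in F_3(s,t)$. Likewise the roots of $G(s,T)$ are $t$ and $t^*$. Thus $F_3(s,t)/F_3(s)$ is quadratic, with conjugation $\sigma_2$. Since $\sigma_2$ fixes $s^*\in F_1$, equation (2) gives
$$s^*\in F_3(s)\cap K_1=\mathbb C(s).$$
So $s^*=\iota_1(s)$ for a real Möbius involution $\iota_1$. Similarly $t^*=\iota_2(t)$.

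**Step 3: the third family is a pencil.**

Make complex Möbius changes of the parameters so that both involutions become sign changes. Bars will still refer to the original real structure. Call a form *even* if it lies in $\operatorname{span}(1,S^2,T^2,S^2T^2)$.

The roots found in Step 2 are now $\pm s$ and $\pm t$. Each of $s,t$ is transcendental over $F_3$, so $G$ is even.

Let $V\subset\mathbb C^4$ be the span of the third polar arc. Since $G$ is even, the four vectors $p(\pm s,\pm t)$ are congruent modulo $V^\perp$. They represent distinct points of a smooth conic, so they span a three-dimensional space. Hence $\dim V^\perp\ge2$, and the third family is a pencil.

**Step 4: normal forms.**

Normalize the pencil by a Möbius change of $z$. The following forms are then even.

| Third first integral | Even forms |
|---|---|
| $\arg z$ | $\ell_1\bar\ell_2$ and $\ell_2\bar\ell_1$ |
| $\lvert z\rvert$ | $\ell_1\bar\ell_1$ and $\ell_2\bar\ell_2$ |
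| $\operatorname{Re}z$ | $\ell_2\bar\ell_2$ and $\ell_1\bar\ell_2+\ell_2\bar\ell_1$ |

Suppose a product $\ell m$ of nonzero $(1,1)$ forms is even, and $\ell$ is irreducible with graph $T=\phi(S)$. The graphs $T=\phi(-S)$ and $T=-\phi(S)$ differ from that of $\ell$, so both are the zero set of $m$. Thus $\phi$ is odd. Up to constant factors,
$$(\ell,m)=(S-\kappa T,\ S+\kappa T)\quad\text{or}\quad(ST-\kappa,\ ST+\kappa),\qquad\kappa\ne0.\tag{5}$$
In particular $m$ is irreducible.

*First two rows, both $\ell_j$ reducible.* Then $z=\alpha(s)\beta(t)$, which is type IV.

*First two rows, both $\ell_j$ irreducible.* Write the even forms as $\ell_1m_1$ and $\ell_2m_2$, so that $m_1/m_2=\bar z^{\pm1}$. If both pairs were of the same kind in (5), then $z$ and $\bar z$ would both be functions of $S/T$, or both of $ST$. This is impossible.

After rescaling $S$ and $T$, the pairs are therefore $S\mp T$ and $1\mp ST$. The four products $\ell_jm_k$ span the same space as
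$$x_0=2S(1-T^2),\quad x_1=(1+S^2)(1-T^2),\quad x_2=(1-S^2)(1+T^2),\quad x_3=2T(1-S^2).$$
The sphere is $x_1^2-x_0^2=x_2^2-x_3^2$. The foliations are the level curves of $x_1/x_0$, $x_3/x_2$ and $x_2/x_1$.

The points $x_1,x_2$ are real, being intersections of real polar lines. So are their orthogonal complements $x_0,x_3$ in the two outer lines. This is VI(c).

*First two rows, exactly one $\ell_j$ irreducible.* By (5) we are in the second row. Replacing $z$ by $1/z$ if necessary, let $\ell_1$ be irreducible.

In the original real parameters, $\ell_1$ defines the graph of a Möbius map $\phi$ with $\bar\phi=\phi\iota_1=\iota_2\phi$. In matrices, $\bar M=\lambda MJ$, where $J$ is a real matrix for $\iota_1$. Conjugating gives $|\lambda|^2J^2=I$, so $\iota_1$ has real fixed points. The same holds for $\iota_2$. We may therefore take $S$ and $T$ real.

By (5), after inverting and rescaling $T$ if necessary, $\ell_1$ is a multiple of $S+iT$. Write $\ell_2=f(S)g(T)$. Since $f\bar f$ and $g\bar g$ are even, $f$ and $g$ are multiples of $b_0+ib_1S$ and $c_0+ic_1T$, with $b_j,c_j$ real. This is type V.

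*Third row.* Suppose $\ell_2$ is irreducible. After inverting $T$ if necessary, $\ell_2$ and $\bar\ell_2$ are multiples of $S\mp\kappa T$. Let $n,n'$ be the parts of $\ell_1,\bar\ell_1$ in $\operatorname{span}(1,ST)$. The terms of odd total degree in the second even form give
$$n\bar\ell_2+n'\ell_2=0.$$
So $\ell_2$ divides $n$, which forces $n=n'=0$. Then $z$ and $\bar z$ are both functions of $S/T$, which is impossible.

Thus $\ell_2$ is reducible, and Lemma 1 applies. Suppose $z=\alpha\beta+\text{const}$. The nonconstant function $\alpha\beta+\bar\alpha\bar\beta$ is invariant under both involutions. Invariance under $\iota_1$ gives
$$(\alpha-\alpha\circ\iota_1)\beta+(\bar\alpha-\bar\alpha\circ\iota_1)\bar\beta=0,$$
so $\bar\beta=c\beta$ for a constant $c$. But $(\alpha+c\bar\alpha)\beta$ is not invariant under $\iota_2$. Therefore $z=\alpha(s)+\beta(t)$, which is type IV. ∎

Propositions 6–10 cover all the cases listed at the end of Section 3. **The Theorem is proved.** ∎

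## 7. Two new examples

**A sum web.** Take the circles of radius 1 centred on $|z|=2$, the circles of radius 2 centred on $|z|=1$, and the vertical lines. This is a web of type IV, and its polar curve consists of two conics and a line.

It differs from the earlier examples with such a polar curve:

- It is not invariant under vertical translations, so it is not of type II.
- Neither conic family has a common point, unlike in Nilov's example [7, Theorem 1.1(c)].
- The vertical lines are not doubly tangent to the envelope of the circles, unlike in Wunderlich's construction.

The product webs give two further families, each with two parameters. Products of circles have been studied as sets under the name of Minkowski products [4].

**A twisted cubic missing from [2].** In VI(a) take
$$Q=(x_0-x_2)^2+(x_1-x_3)^2+x_0^2-2x_3^2 .$$
In terms of the three roots, the sphere is
$$(1+t_1^2)(1+t_2^2)(1+t_3^2)+t_1^2t_2^2t_3^2=2 .$$
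This equation has solutions with distinct positive $t_i$, and all its partial derivatives are nonzero there. So it defines a real hexagonal web.

Its polar cubic meets the sphere where $(1+t^2)(2+3t^2-t^4)=0$, that is, in two real points. The cubics of [2, Theorem 1] are
$$[m(t^2-1):t(t^2-1):mct:mct^2],\qquad m,c>0.$$
They meet the sphere where
$$(t^2-1)\bigl((t^2-1)(t^2+m^2)-m^2c^2t^2\bigr)=0,$$
that is, in four real points. Hence our web is not Möbius equivalent to any of them.

The case omitted in [2] is the one in which both boundary circles have real equations but one has no real points. Here that circle is $x_3=0$. Our proof does not use the classifications in [1, 2, 11].
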